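\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbb K}
\renewcommand{\P}{\mathbb P}
\newcommand{\WW}{\mathcal W}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\TT}{\mathcal T}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Fib}{Fib}
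\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Spec}{Spec}

\title[Symmetric powers of closed surfaces]{Homological mirror symmetry for the symmetric powers of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a closed surface of genus $g$ and let $n\ge 2$. When $n\ge g$ or $2n<g$, we prove that the Fukaya category of the compact symplectic manifold $\Sym^n(C)$, constructed relative to a divisor, is equivalent to a category of matrix factorizations. Up to stabilization, the mirror is a small resolution of the hypersurface $X_0\cdots X_n=Qt_1\cdots t_g$ over a product of $g$ Tate curves, with potential $\sum X_i\pm\sum t_j$. The range includes $\Sym^g(C)$, where Heegaard Floer homology is defined, and varieties of general type of every dimension $n\geq 2$. We first treat punctured surfaces, for all $n$ and $g$, by matching boundary connected sums with blow-ups. We then fill in the punctures by deformation theory.
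\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivating examples}

Let $C$ be a closed oriented surface of genus $g$. For $g=0$ we have $\Sym^n(C)=\C P^n$. Its mirror is the function $X_0+\dots+X_n$ on the torus $X_0\cdots X_n=Q$, where $Q$ is the Novikov parameter. For $g=n=1$ the mirror is the Tate curve with parameter $Q$ (see \cite{LPe}).

The second example can be put in the same shape as the first. Let $\mathcal E$ be the total space of the Tate family over a disc with coordinate $t$. Consider the function $X_0+X_1-t$ on the hypersurface $X_0X_1=Qt$ in $\A^2\times\mathcal E$. Away from $t=0$ its critical locus is the fibre $t=Q$, and it is nondegenerate in the normal directions. This suggests that for general $g$ and $n$ one should look at
\begin{equation}\label{model}
\{X_0\cdots X_n=Qt_1\cdots t_g\}\subset\A^{n+1}\times\mathcal E^g,\qquad
X_0+\dots+X_n\pm(t_1+\dots+t_g).
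\end{equation}
Over the nodes of the Tate curves this hypersurface has singularities of the form $X_0\cdots X_n=v_1\cdots v_k$. Lekili and Polishchuk \cite{LP2} used a small resolution of exactly this singularity to propose mirrors to the symmetric powers of punctured spheres, and proved their conjecture for symmetric squares. They had treated higher-dimensional pairs of pants in \cite{LP1}. We will see that their resolution also governs closed surfaces of higher genus.

For $n=1$ and $g\ge2$, mirror symmetry is due to Seidel \cite{Se} and Efimov \cite{Ef}. For surfaces with boundary, the Fukaya categories of symmetric powers have combinatorial descriptions and gluing formulas \cite{LOT,Au,MR,Dai,SZ}. We know of no earlier mirror description of the Fukaya category of $\Sym^n(C)$ for closed $C$ with $g,n\ge2$. One difficulty is that the first Chern class remains nonzero however many points are removed from $C$, so that no $\Z$-grading is available.

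\subsection{Formulation of the main results}

Choose $m\ge1$ points of $C$, labelled $p=1,\dots,m$, and let $\Sigma$ be their complement. Set
\[
\ov M=\Sym^n(C),\qquad D_p=p+\Sym^{n-1}(C),\qquad D=\bigcup_p D_p,\qquad M=\ov M\setminus D=\Sym^n(\Sigma).
\]
The divisor $D$ is ample and has simple normal crossings. We give $\ov M$ a K\"ahler form in the class of $D$.

In Sec.~\ref{toric-sec} we construct a smooth toric variety $Y$, locally of finite type, with an action of $\Z^g$. It carries invariant functions $X_0,\dots,X_n$, $t_1,\dots,t_g$ and $U_l,V_l$ ($1\le l<m$), which satisfy
\begin{equation}\label{relation}
X_0\cdots X_n=t_1\cdots t_g\,V_1\cdots V_{m-1}.
\end{equation}
For $\eps=\pm1$ put
\[
w=X_0+\dots+X_{n-1}+\eps(t_1+\dots+t_g)+U_1V_1+\dots+U_{m-1}V_{m-1}.
\]

\begin{thm}\label{open-thm}
There is a sign $\eps$ such that for all $g,n\ge0$ and $m\ge1$ the wrapped Fukaya category $\WW(M)$ is equivalent to $\MF(Y/\Z^g,w)$, as a $\Z/2$-graded category.
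\end{thm}

To pass to $\ov M$, let $R=\C[\![q^{1/e}]\!]$ for some $e\ge1$, and let $\K$ be its field of fractions. For $\lambda$ in the maximal ideal of $R$, let $\FF(\ov M,D)_\lambda$ be the relative Fukaya category over $R$ at the value $\lambda$ of the potential. Its definition is recalled in Sec.~\ref{rel-sec}; the variable $q$ counts intersections with $D$. We write $\FF(\ov M)_\lambda=\FF(\ov M,D)_\lambda\otimes_R\K$.

On the B-side, complete $Y\times\Spec R$ along the common zero locus of $q$ and all the functions $X_i,t_j,U_l,V_l$, and let $\fY$ be the quotient by $\Z^g$. This is a small resolution of the hypersurface \eqref{relation} in the product of $g$ formal Tate curves and a formal polydisc.

\begin{thm}\label{main-thm}
Let $n\ge2$ and $m\ge3n+3$, and assume that $n\ge g$ or $2n<g$. There are constants $c\in\C^*$ and $c'\in\C$, with $c'=0$ unless $n=g$, such that for
\[
W=w+cq\,(X_n+U_1+\dots+U_{m-1})+c'q^m
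\]
and for all $R$ and $\lambda$ as above there are equivalences
\[
\FF(\ov M,D)_\lambda\simeq\MF_0(\fY,W-\lambda),\qquad
\FF(\ov M)_\lambda\simeq\MF(\fY,W-\lambda)\otimes_R\K .
\]
Here $\MF_0$ consists of the objects on whose reduction to $\C$ the functions $X_n,U_1,\dots,U_{m-1}$ act nilpotently.
\end{thm}

The $U_l$ are Lagrange multipliers imposing $V_l=-cq$. If we eliminate them and rescale $X_n$, we obtain the model \eqref{model} with $Q=\pm(cq)^m$, up to the constant $c'q^m$. In particular, the mirror map is only a rescaling of $q$.

\begin{rmk}
1. For $n\ge g$, the critical points of \eqref{model} with $t_j\neq0$ have all $X_i$ equal to some $\zeta$ with $\zeta^{n+1-g}=\pm Q$. For each $\zeta$ they form the $g$-th power of a Tate curve. These $n+1-g$ copies of the mirror of the Jacobian reflect the Abel--Jacobi map, whose general fibre is $\P^{n-g}$. For $n=g$, the Lagrangians of $\FF(\ov M,D)$ include the Heegaard tori of \cite{OS}.

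2. We do not treat closed surfaces in the range $g/2\le n\le g-1$. There the degree count of Sec.~\ref{end-sec} allows corrections to the potential, or more general deformations. We do not determine $\eps$, $c$ and $c'$. Our Fukaya category of $\ov M$ is built from exact Lagrangians in $M$ satisfying a homological condition (Sec.~\ref{rel-sec}), and we do not compare it with versions that allow all Lagrangians.
\end{rmk}

\subsection{Description of the toric variety}\label{toric-sec}

Let $Z$ be a smooth toric variety, locally of finite type. Let $\varphi$ be a monomial whose divisor is reduced, with totally ordered components $\Delta_\alpha$. Start from $Z\times\A^n$, with coordinates $X_0,\dots,X_{n-1}$ on $\A^n$ and divisors $H_i=\{X_i=0\}$. For each $\alpha$ in turn, blow up successively
\[
\Delta_\alpha\cap H_0,\quad \Delta_\alpha\cap H_1,\quad\dots,\quad\Delta_\alpha\cap H_{n-1},
\]
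where at each step the letters denote strict transforms. Over an affine chart of $Z$ this is a finite process. We call the result $\ov Y_n(Z)$, and put $Y_n(Z)=\ov Y_n(Z)\setminus\bigcup H_i$.

Consider a chart of $Z$ on which $\varphi=v_1\cdots v_k$, with the coordinates $v_\alpha$ in the given order. Following the blow-ups, one finds that its preimage is covered by charts indexed by the monotone lattice paths from $(0,1)$ to $(n,\infty)$ in $\{0,\dots,n\}\times\{1,\dots,k,\infty\}$. In the chart of a path, the coordinates $v_\alpha$ and $X_i$ are replaced by coordinates $z_{i\alpha}$, one for each point of the path other than $(n,\infty)$, and
\begin{equation}\label{charts}
v_\alpha=\prod_i z_{i\alpha},\qquad X_i=\prod_\alpha z_{i\alpha},\qquad H_i=\{z_{i\infty}=0\}\qquad(i<n).
\end{equation}
The open set $Y_n(Z)$ is covered by the paths through $(n,k)$. On it the function $X_n=\varphi/(X_0\cdots X_{n-1})$ is regular. Locally over $Z$, it is the projective small resolution of $X_0\cdots X_n=v_1\cdots v_k$ from \cite[Prop.~2.4.2, Cor.~4.3.2]{LP2}.

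Let $\TT$ be the toric surface whose maximal cones are spanned by $(l,1)$ and $(l+1,1)$, for $l\in\Z$. The character $t=(0,1)$ vanishes on an infinite chain of projective lines $\Delta_l$. The shear $(l,1)\mapsto(l+1,1)$ generates an action of $\Z$. The quotient of the completion of $\TT$ along $t=0$ is the formal Tate curve. We take
\[
Z=\TT^g\times(\A^2_{U,V})^{m-1},\qquad \varphi=t_1\cdots t_gV_1\cdots V_{m-1},
\]
and order the components of the divisor first by the factor of $Z$ and then by $l$. This order is preserved by $\Z^g$. We set $Y=Y_n(Z)$ and $\ov Y=\ov Y_n(Z)$. On the quotient, the two branches at a node are blown up one after the other, as in Hironaka's example of a non-projective threefold.

\subsection{The compactified model and the plan of the proof}

As in \cite{LP2}, Theorem~\ref{open-thm} comes by localization from a version with a stop. Put one stop at the $m$-th puncture, and write $\WW_n(\Sigma)$ for the resulting partially wrapped Fukaya category of $\Sym^n(\Sigma)$.

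\begin{thm}\label{stop-thm}
For the same sign $\eps$ and all $g,n\ge0$, $m\ge1$, one has $\WW_n(\Sigma)\simeq\MF(\ov Y/\Z^g,w)$.
\end{thm}

We prove this for all $n$ at once. On each side the categories form a complex in the sense of Christ, Dyckerhoff and Walde \cite{CDW}. By Shende and Zhou \cite{SZ}, building on Manion and Rouquier \cite{MR}, boundary connected sums of surfaces give tensor products of complexes. We show that the blow-ups above produce the same tensor products. It then remains to treat the annulus and the one-holed torus.

For Theorem~\ref{main-thm} we follow the deformation-theoretic strategy of Seidel and Sheridan \cite{Se,Sh}. The missing $\Z$-grading is replaced by a noncommutative grading like that of bordered Floer homology \cite{LOT}. On the B-side the noncommutativity appears because $\Z^g$ does not commute with the torus acting on $Y$.

\medskip\noindent
{\it Conventions.} We work over $\C$. Categories are pre-triangulated and split-closed, also after extension of scalars. Tensor products and colimits are formed in categories of modules. We write $D(\C)$ for the category generated by one object with endomorphisms $\C$, and $\Fib=\Cone[-1]$.

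\section{Preliminaries}

\subsection{Gradings}

Let $\Gamma$ be a group with a central cyclic subgroup generated by an element $1$, and with a homomorphism $\Gamma\to\Z/2$ for which $1$ is odd. We write central elements additively. In a {\it $\Gamma$-graded} $A_\infty$-category the morphism spaces are graded by $\Gamma$, and the degree of $\mu^d(a_d,\dots,a_1)$ is the product of the degrees of the $a_i$, plus $2-d$. For abelian $\Gamma$ see \cite[Sec.~2.1]{LP2}.

Adding formal translates of objects turns such a category into a cyclically graded category with a $\Gamma$-action in which $1$ acts as the shift. So the usual homological algebra applies. The tensor product of a $\Gamma'$-graded and a $\Gamma''$-graded category is graded by the central product of $\Gamma'$ and $\Gamma''$. Full faithfulness and split-generation can be tested after collapsing the grading to $\Z/2$. The Hochschild cochains whose degree lies in a given central subgroup containing $1$ form a dg Lie algebra.

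\subsection{Matrix factorizations}\label{mf-sec}

Let $w$ be a linear combination of monomials on a smooth toric variety $Y$, and assume that the corresponding characters are linearly independent. Differentiating along the torus shows that each of these monomials vanishes on the critical locus. Let $\Gamma_0$ be the quotient of $\Z\oplus(\text{character lattice})$ in which each of them is identified with $2\in\Z$. Characters are even. We write $\MF(Y,w)$ for the category of $\Gamma_0$-graded matrix factorizations \cite[Sec.~2.3]{LP2} with quasi-compact support. We use the same grading on toric strata, and omit $w$ when it is clear.

For the varieties of Sec.~\ref{toric-sec} the group $\Gamma_0$ does not depend on $n$. The action of $\Z^g$ makes $\MF(Y,w)$ a category graded by $\Gamma_B=\Gamma_0\rtimes\Z^g$. Collapsing this grading to $\Z/2$ gives $\MF(Y/\Z^g,w)$, the category of $\Z^g$-equivariant matrix factorizations. Indeed, the toric charts form a locally finite cover of the critical locus, with finitely many orbits, all free. So the equivariant category is split-generated by sums of translates of objects with quasi-compact support.

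We use the following standard facts. Matrix factorizations form a Zariski sheaf of categories supported on the critical locus. Restriction to the complement of a smooth divisor is the quotient by the push-forwards from that divisor. There is a K\"unneth formula \cite{Pr}. Finally, let $\pi$ be the blow-up of a smooth centre of codimension two. Then Orlov's semiorthogonal decomposition holds \cite{LS}: the functor $\pi^*$ and the pull-push from the centre through the exceptional divisor are fully faithful, their images generate, and there are no morphisms from the second image to the first.

\subsection{Complexes of categories}\label{cx-sec}

A {\it complex} is a sequence of categories $\CC_n$, $n\ge0$, with functors $E:\CC_n\to\CC_{n+1}$ such that $E^2=0$. The vanishing of a functor is a property, so an equivalence of complexes is just a sequence of equivalences with isomorphisms making them commute with $E$.

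Let $B=(B_{a,b})$ be a bicomplex, with commuting differentials $E'$ and $E''$. Following \cite{CDW}, let $\Tot(B)_n$ be the universal category with functors $F:B_{a,b}\to\Tot(B)_n$ for $a+b=n$, and natural transformations
\[
\theta:FE'\to FE''\quad\text{on }B_{a,b},\text{ for }a+b=n-1.
\]
Its differential is defined on $B_{a,b}$ by
\begin{equation}\label{tot-d}
EF=\Fib(\theta)[-b],\qquad E\theta=\text{the identity of }FE'E''[-b-1].
\end{equation}
Put $\CC\boxtimes\CC'=\Tot(\CC\otimes\CC')$. Suppose that $E\theta$ in \eqref{tot-d} is multiplied by nonzero scalars depending on $(a,b)$. This does not change the isomorphism class of $E$: for fixed $n$ the transformations $\theta$ are arranged along a line, so the scalars can be absorbed by rescaling the functors $EF$.

Passing to right adjoints identifies $\Tot(B)_n$ with the category of pairs $(z,\Phi z\to z)$, where $z\in\bigoplus_{a+b=n} B_{a,b}$ and $\Phi=E'(E'')^R$. Suppose that $E'$ commutes with the right adjoint $(E'')^R$, as it does for a tensor product. Then $\Phi^2=0$ and $Fz=z\oplus\Phi z$. Hence the functors $F$ are fully faithful, their images generate, and the only morphisms between different images are
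\begin{equation}\label{tot-hom}
\Hom(Fz,Fz')=\Hom(E''z,E'z'),\qquad z\in B_{a+1,b},\quad z'\in B_{a,b+1}.
\end{equation}

The product $\boxtimes$ is associative for geometric reasons \cite{SZ}. We need a graded version for triple complexes, so we give a direct argument.

\begin{lem}\label{assoc-lem}
(i) For a triple complex $(B_{a,b,c})$, totalizing first in $(a,b)$ and totalizing first in $(b,c)$ give naturally equivalent complexes. The equivalence commutes with the functors from $B_{a,b,c}$ up to shifts, which vanish for $c=0$.

(ii) Suppose that an autoequivalence of $\Tot(B)$ is natural in the bicomplex $B$ and commutes with the functors $F$ up to shifts, which vanish for $b=0$. Then it is naturally isomorphic to the identity.
\end{lem}

\begin{proof}
By the Yoneda lemma, natural operations on $B_{a,b,c}$, and morphisms and homotopies between them, are the same as objects, morphisms and homotopies in the totalization of the free triple complex on one object of degree $(a,b,c)$. The same holds for bicomplexes.

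(i) Let $G$ be the functor from $B_{a,b,c}$ to either totalization. Let $G_i$, $G_{ij}$, $G_{123}$ be its composites with the indicated differentials. Shift $G$ by $bc+c(c+1)/2$ on the second side. The shifts in \eqref{tot-d} then agree on the two sides, and we suppress them.

In degree $n$ both categories have the following presentation. For $a+b+c=n-1$ there is a three-term complex $G_1\to G_2\to G_3$, that is, two arrows and a null-homotopy of their composite. On the first side it is recorded as an arrow $\Cone(G_1\to G_2)\to G_3$, and on the second as an arrow $G_1\to\Fib(G_2\to G_3)$. For $a+b+c=n-2$, precomposing with the second differential gives a complex $G_{12}\to0\to G_{23}$, whose null-homotopy is an arrow $h:G_{12}\to G_{23}$. On either side, the naturality of the outer $\theta$ with respect to the inner one is a homotopy between $\pm h$ and the composite $G_{12}\to G_{13}\to G_{23}$.

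These data are indexed by the two kinds of triangles in the standard triangulation of $\{a+b+c=n\}$. This is a contractible complex, so any signs can be removed by rescaling the arrows. Thus the two categories are identified.

On both sides $EG$ is the total object of the three-term complex. It remains to compare $E$ on the arrows and homotopies of the presentation, and we may do this in the free case. There the category containing the $G_{ij}$ is the derived category of the quiver $G_{12}\to G_{13}\to G_{23}$. Since $E^2=0$, the functor $E$ sends $G_1\to G_2\to G_3$ to an exact triangle, whose vertices are the cones of the three nontrivial paths. Such a triangle is unique up to rescaling its first two arrows. The next category is $D(\C)$, and $E$ sends each $G_{ij}$ to its generator $G_{123}$, so the image of the homotopy is unique. Hence the two differentials differ by scalars on the arrows. These form a cocycle on the triangulation, so the differentials are isomorphic.

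(ii) In the free case $\theta$ spans the morphisms from $FE'$ to $FE''$. So all the shifts vanish, and each $\theta$ is multiplied by a scalar. After rescaling the functors $F$, the autoequivalence is the identity on each $\Tot(B)_n$. What remains is an automorphism of $E$. It is a scalar on each $EF$, and since $E\theta$ is invertible the scalar depends only on $n$. We remove it by rescaling the identity functors of the categories $\Tot(B)_n$.
\end{proof}

By naturality, these equivalences respect gradings and linear structures over a base scheme.

\subsection{Deformations}\label{def-sec}

A curved deformation $\mathcal A$ of an $A_\infty$-category $\mathcal A_0$ over $\C[\![q]\!]$ is a Maurer--Cartan element $\alpha=\sum_{l\ge1}q^l\alpha_l$ in its Hochschild complex. We use strictly unital models and normalized cochains. Let $\mathcal A_\lambda$ be the split-closure of the $R$-linear category of twisted complexes with an odd cochain $b$, vanishing modulo the maximal ideal, such that $\sum_{d\geq 0}\mu^d(b,\dots,b)+\lambda=0$. It depends only on the gauge class of $\alpha$.

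Restriction to a split-generating subcategory is a quasi-isomorphism of Hochschild dg Lie algebras \cite{Ke}. So deformations can be transferred between split-generating subcategories, uniquely up to gauge and compatibly with gradings. This does not change $\mathcal A_\lambda$, because for any summand $G$ of a twisted complex, $G\oplus G[1]$ is again a twisted complex.

\begin{lem}\label{gauge-lem}
Let $\alpha$ and $\beta$ be Maurer--Cartan elements.

(i) Suppose that $\alpha\equiv\beta$ modulo $q^l$ with $l\ge2$, and let $a=[\alpha_1]$. Then $\alpha_l-\beta_l$ is a cocycle, and its class is killed by $[a,-]$. If this class lies in the image of $[a,-]$, then a gauge transformation makes $\alpha\equiv\beta$ modulo $q^{l+1}$.

(ii) Suppose that $\mathcal A_0$ is a finite-dimensional $A_\infty$-algebra. If $\alpha$ and $\beta$ are gauge equivalent modulo every power of $q$, then they are gauge equivalent. The same holds if we allow the addition of a constant multiple of $q^m$ in both the hypothesis and the conclusion.
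\end{lem}

\begin{proof}
(i) Subtract the two Maurer--Cartan equations in orders $l$ and $l+1$ to get the first assertion. For the second, use a gauge parameter $q^{l-1}u+q^lv$ with $u$ a cocycle. It changes nothing below order $l$, and changes the coefficient of $q^l$ by $[u,\alpha_1]-dv$.

(ii) Give weight $s-1+2l$ to $q^l$ times a cochain of length $s$. Truncation by weight presents the gauge action as an inverse limit of actions of unipotent algebraic groups on affine spaces. At each level, the elements carrying $\alpha$ to $\beta$ form a nonempty coset of an algebraic subgroup. The images of these cosets at any fixed level form a decreasing chain of closed subvarieties, which stabilizes. So the inverse limit is nonempty. For the last assertion, multiply the group by $\mathbb G_a$.
\end{proof}

\section{A-side}

\subsection{Fukaya categories with one stop}

Put $\kappa=n+1-g$. By \cite{Ma} we have $c_1(\ov M)=\kappa[D_p]-\Theta$, where $\Theta$ is the pull-back of the polarization of the Jacobian. For $n\ge2$ we have $\pi_1(M)=H_1(\Sigma)$, and $c_1(M)=-\Theta$ vanishes on spheres. So the fundamental group of the Lagrangian Grassmannian bundle of $M$ is a central extension
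\[
0\to\Z\to\Gamma\to H_1(\Sigma)\to0,
\]
whose commutator is, up to sign, twice the intersection form. Adding a point near the stop identifies these groups for different $n\ge2$, and maps the groups for $n\le1$ to them. Thus all the categories $\WW_n(\Sigma)$ are $\Gamma$-graded. Parity is defined by orientations. For a boundary connected sum, $\Gamma$ is the central product of the groups of the summands.

We use the following result. A stop is regarded as a sectorial boundary arc.

\begin{thm}[{\cite[Thms.~1.5, 1.8]{SZ}}]\label{SZ-thm}
The symmetric powers of a surface with stops can be given the structure of Weinstein sectors, which are the usual symmetric powers if there are no stops. The assignment $\Sigma\mapsto\WW_\bullet(\Sigma)=\bigoplus_n\WW(\Sym^n\Sigma)$ is defined over $\Z$. It is functorial for inclusions of sectors, and takes disjoint unions to tensor products. It takes gluing along strips to the relative tensor product over copies of
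$\UU=\WW_\bullet(\mathrm{strip})=(D(\C),D(\C),0,\dots)$.
\end{thm}

As explained in \cite{SZ}, a stop makes $\WW_\bullet(\Sigma)$ a complex. The functor $E$ takes the product with the small arc $T$ around the stop. Removing the stop replaces $\WW_n$ with its quotient by the image of $E$. By Auroux's theorem \cite{Au} (see also \cite{GPS,LP1}), if some disjoint arcs cut $\Sigma$ into discs with at most one stop each, then their $n$-fold products generate $\WW_n$. Morphisms between such products are spanned by $n$-tuples of Reeb chords and identity morphisms.

To {\it merge} two stops is to attach a disc with three stops along them. The next statement is \cite[Thm.~1.12]{SZ} and the discussion following it, with gradings added.

\begin{prop}\label{merge-prop}
Merging two stops with differentials $E',E''$ freely adjoins a natural transformation $\theta:E'\to E''$ to $\WW_\bullet$. On the original category the new differential is $\Fib(\theta)$, up to shift. For a boundary connected sum, there is a $\Gamma$-graded equivalence
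\[
\WW_\bullet(\Sigma'\natural\Sigma'')\simeq\WW_\bullet(\Sigma')\boxtimes\WW_\bullet(\Sigma'').
\]
\end{prop}

\begin{proof}
For the disc with three stops, $\WW_0=D(\C)$, and $\WW_1$ is the derived category of the quiver $\theta:T'\to T''$, with $T=\Fib(\theta)$. Further, $\WW_2=D(\C)$ is generated by $T'\times T''$, and the higher terms vanish. This is the free $\UU\otimes\UU$-module on one object with an arrow $\theta$ freely adjoined. Tensor products preserve colimits, so the first two assertions follow from Theorem~\ref{SZ-thm}.

The transformation $E\theta$ is induced by a morphism $T\times T'\to T\times T''$ between generators of $D(\C)$. It is invertible because $E^2=0$, so it is a scalar.

All these functors come from inclusions of sectors, so they lift to graded categories, and $\theta$ is homogeneous. For a boundary connected sum, normalize the shifts of the functors $F$ so that each $\theta$ has degree zero. Then $EF=\Fib(\theta)[r_{a,b}]$, and the invertibility of $E\theta$ gives $r_{a+1,b}=r_{a,b+1}+1$. After shifting each $\WW_n$ we have $r_{a,b}=-b$, as in \eqref{tot-d}.
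\end{proof}

\subsection{The annulus and the one-holed torus}\label{blocks-sec}

For the annulus with one stop, the complex is
\begin{equation}\label{annulus}
D(\C)\to D(\C[U])\to0,\qquad E(\C)=\Cone(U),
\end{equation}
where $U$ is the Reeb chord around the boundary without a stop.

For $s\in\C^*$ define a three-term complex $\KK(s)$ as follows. Its outer terms are $D(\C)$. The middle term is obtained from $D(\P^1)$ by freely adjoining an even morphism $\theta:\OO_\infty\to\OO_0$ between skyscraper sheaves, and $E(\C)=\Fib(\theta)$. On $D(\P^1)$ the next differential is the sum of the derived fibres at $\infty$ and at $0$, suitably shifted. The Koszul resolutions given by $z^{-1}$ and $z$ provide bases $(1,\epsilon_\infty)$ of $\OO_\infty|_\infty$ and $(1,\epsilon_0)$ of $\OO_0|_0$. We set
\begin{equation}\label{antidiag}
E\theta:\quad 1\mapsto\epsilon_0,\qquad\epsilon_\infty\mapsto s\cdot 1.
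\end{equation}
The grading group is the central extension of $\Z^2$ by $\Z$ generated by $\deg z$ and $\deg\theta$, with the unique commutator for which \eqref{antidiag} is homogeneous.

\begin{lem}\label{A-torus}
The complex of the one-holed torus with one stop is equivalent to $\KK(s)$ for one of $s=\pm1$, compatibly with the gradings.
\end{lem}

\begin{proof}
Start with the annulus having one stop on each boundary. Its category $\WW_1$ is generated by two arcs $L_0,L_1$ with two chords $L_0\to L_1$. So it is $D(\P^1)$, and the arcs around the stops are $\OO_\infty$ and $\OO_0$. The category $\WW_2$ is generated by $L_0\times L_1$ and equals $D(\C)$. The higher terms vanish.

By an arc slide, each of the two differentials sends both $L_0$ and $L_1$ to this generator. It kills the cone of one chord, so that chord acts invertibly. The other chord acts by zero, since it has a different weight in $H_1$. Thus the two differentials are the fibres at $0$ and at $\infty$.

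Merging the stops gives the one-holed torus. By Proposition~\ref{merge-prop}, its category $\WW_1$ and the object $E(\C)$ are as in $\KK(s)$. The morphism $\theta$ is even: if the two old arcs are oriented so as to be homologous, then the new arc $T$ is their difference. The category $\WW_2$ does not change, since fibre functors at distinct points are orthogonal. For the same reason, the restriction of $E$ to $D(\P^1)$ is their direct sum.

The map $E\theta$ is invertible since $E^2=0$. It is homogeneous, and $\epsilon_\infty,\epsilon_0$ have opposite nonzero weights in $H_1$. So after rescaling one of the two summands it has the form \eqref{antidiag}. This also identifies the grading groups. Everything is defined over $\Z$, so $s=\pm1$.
\end{proof}

\subsection{The relative Fukaya category}\label{rel-sec}

In the rest of this section we assume the hypotheses of Theorem~\ref{main-thm}. Let $e_p\in H_1(M)$ be the class of the Reeb orbit around $D_p$. The only relation among these classes is $\sum e_p=0$.

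A {\it brane} is a closed connected exact spin Lagrangian $L\subset M$ with a local system of finite rank, such that no $e_p$ lies in the image of $H_1(L;\mathbb Q)$. The last condition is mild: any compact $L\subset M$ satisfies it once each marked point is replaced with two nearby points.

The relative Fukaya category $\FF(\ov M,D)$ is the curved deformation of the exact Fukaya category of branes over $\C[\![q_1,\dots,q_m]\!]$ in which a disc $u$ has weight $\prod q_p^{u\cdot D_p}$. Setting all $q_p=q$ gives the categories $\FF(\ov M,D)_\lambda$, as in Sec.~\ref{def-sec}.

We use the construction of Perutz and Sheridan \cite{PS}. As their system of divisors we take the $D_{p'}$ for $n+1$ points $p'$ near each $p$. Their semipositivity hypothesis does not hold as stated, because of the class $\Theta$. Its role is to ensure that $c_1(u)\ge0$ for the holomorphic spheres $u$ of almost complex structures near the given one \cite[Rem.~1.4 and Sec.~1.5]{PS}, and this can be checked directly.

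If $n\ge g$, then $c_1(u)=\kappa\,(u\cdot D_p)\ge0$. If $2n<g$, choose a general complex structure on $C$, so that its gonality exceeds $n$. The Abel--Jacobi map is then an embedding, and $\Theta$ is represented by a K\"ahler form on $\ov M$. This form tames all nearby almost complex structures and has zero integral over spheres. So there are no nonconstant holomorphic spheres.

Besides the fact that $\FF(\ov M,D)$ deforms the exact category, we use only one disc count (Lemma~\ref{first-lem}) and the following consequence of the index formula, as in \cite[Sec.~3]{Sh}. The boundary of a small disc transverse to $D_p$ defines a central element $\delta_p\in\Gamma$ over $-e_p$. For every quotient $\Gamma'$ of $\Gamma$ over $\Z/2$, the $\Gamma'$-graded branes form a $\Gamma'$-graded category with $\deg q_p=\delta_p$. There is a sphere in $\ov M$ that meets each $D_p$ once, given by a pencil of degree two for a suitable complex structure on $C$. Hence
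\begin{equation}\label{sum-delta}
\delta_1+\dots+\delta_m=2\kappa .
\end{equation}

Our branes will not be $\Gamma$-graded. However, if $\pi_1(L)$ has finite image in $\Gamma'$, then $L$ equipped with the regular representation of this image is $\Gamma'$-graded.

\subsection{Symplectic cohomology}

For $J=(j_p)\in\Z_{\ge0}^m$ with support $I$ of size at most $n$, let $S_I$ be the normal torus bundle over the open stratum of $\bigcap_{p\in I}D_p$. Put $SH_J=H^*(S_I)$ and $|J|=\sum j_p$. For larger supports put $SH_J=0$. The open stratum is affine of dimension $n-|I|$, so $H^d(S_I)=0$ for $d>n$.

\begin{lem}\label{SH-lem}
There is an isomorphism $HH^*(\WW(M))\simeq\bigoplus_J SH_J$, in which $H^d(S_I)\subset SH_J$ has degree $d+\sum_p j_p(2-\delta_p)$. We have $SH_J\cdot SH_{J'}\subset SH_{J+J'}$. If $j_p>0$, then multiplication by $1\in H^0(S_{\{p\}})\subset SH_{e_p}$ is an isomorphism $SH_J\to SH_{J+e_p}$, where $e_p$ also denotes the basis vector of $\Z^m$.
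\end{lem}

\begin{proof}
Since $M$ is Weinstein, the closed--open map $SH^*(M)\to HH^*(\WW(M))$ is a ring isomorphism \cite{Ga,CDGG,GPS}. It preserves degrees. By \cite[Thm.~1.1]{GP}, there is a multiplicative spectral sequence converging to $SH^*(M)$ with first page $\bigoplus SH_J$. The product on this page adds the vectors $J$, restricts the classes to a common stratum and takes their cup product.

The summand $SH_J$ lies in the homology class $\sum j_pe_p$. Since $m>2n$, different vectors with supports of size at most $2n$ give different classes. So there are no further differentials and no extension problems, additive or multiplicative.
\end{proof}

\section{B-side}

Let $Z$ be as in Sec.~\ref{toric-sec}, with a potential $w_Z$. We equip $\ov Y_n(Z)$ with the potential $w_Z+X_0+\dots+X_{n-1}$. The divisor $H_{n-1}$ is isomorphic to $\ov Y_{n-1}(Z)$, compatibly with the potentials. Let $N$ be its normal bundle and $i$ its inclusion. Put
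\[
\CC_n(Z)=\MF(\ov Y_n(Z)),\qquad E=i_*(N\otimes-)[-1]:\CC_{n-1}(Z)\to\CC_n(Z).
\]
Suppose that a chart \eqref{charts} meets $H_j$ with $j\le n-2$. Then $X_{n-1}=z_{n-1,\infty}$ is a coordinate which occurs in no other term of the potential. Therefore:
\begin{equation}\label{no-crit}
\text{the potential has no critical points along $H_j$ for $j\le n-2$.}
\end{equation}
The same holds for its restrictions to $H_j$ and to the preimage in $H_j$ of a toric divisor of $Z$ other than the $\Delta_\alpha$. In particular $E^2=0$, so $\CC(Z)$ is a complex. If there are no divisors $\Delta_\alpha$, it is $\MF(Z,w_Z)$ placed in degree $0$.

\subsection{Adding one divisor}

Write $S_n=\ov Y_n(Z)$. Let $\Delta$ be a further toric divisor of $Z$, and let $S_n^\Delta\subset S_n$ be its preimage. Adding $\Delta$ at the end of the ordered list produces blow-ups $\pi:\wt S_n\to S_n$.

\begin{prop}\label{blowup-prop}
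The complex $\MF(\wt S_\bullet)$ is canonically equivalent to the totalization of the two-row bicomplex $E'':\MF(S_\bullet)\to\MF(S^\Delta_\bullet)$ given by restriction. The equivalence commutes with symmetries of the data, and with restriction to toric open sets and to further toric divisors of $Z$.
\end{prop}

\begin{proof}
Put $H=H_{n-1}$ and $H'=H_{n-2}$ in $S_n$. Let $\wt H,\wt H'$ be their strict transforms, and let $B,B'$ be the exceptional divisors over $H\cap S_n^\Delta$ and $H'\cap S_n^\Delta$. By \eqref{charts},
\[
\pi^{-1}H=\wt H\cup B,\qquad\pi^{-1}H'=\wt H'\cup B',\qquad\wt H'\cap B=\emptyset .
\]
Let $F_0=\pi^*$. For $y\in\MF(S_{n-1}^\Delta)$, let $F_1y$ be the pull-back of $N\otimes y[-1]$ to $B$, pushed forward to $\wt S_n$. The normal bundle of $\wt H$ is $\pi^*N(-B)$. So the exact sequence
\begin{equation}\label{ses}
0\to\OO_{\wt H}(-B)\to\OO_{\pi^{-1}H}\to\OO_B\to0
\end{equation}
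gives an exact triangle of functors $EF_0\to F_0E'\xrightarrow{\theta}F_1E''$, where $E'$ is the differential in the rows.

The map $\pi$ is a composite of $n$ blow-ups, with centres isomorphic to $H_j\cap S_n^\Delta$. By \eqref{no-crit}, only the last centre contributes to Orlov's decomposition. Hence $F_0$ and $F_1$ are fully faithful, their images generate, and $\Hom(F_1y,F_0x)=0$. By adjunction, $\theta$ induces
\[
\Hom(F_0x,F_1y)=\Hom(x,\pi_*F_1y)=\Hom(E''x,E'y).
\]
The divisors $H$ and $S_n^\Delta$ are transverse, so $E'$ commutes with $(E'')^R$. Comparing with \eqref{tot-hom}, we get the equivalence in each degree.

It remains to check the rest of \eqref{tot-d}. Restrict \eqref{ses} to $B'$:
\begin{equation}\label{ses2}
0\to\OO_{B'\cap\wt H}(-B)\to\OO_{B'\cap\pi^{-1}H}\to\OO_{B'\cap B}\to0 .
\end{equation}
Twisted by the normal bundles of $H$ and $H'$, these three sheaves are kernels of functors on $\MF(S_{n-2}^\Delta)$. The first gives $EF_1$. The third gives $F_1E'$, since $B'\cap B=\pi^{-1}H'\cap B$. The second factors through $\MF(H'\cap S_n^\Delta)=0$. So the connecting map is an isomorphism $F_1E'[-1]\simeq EF_1$.

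Finally, the restriction of \eqref{ses} to $\pi^{-1}H'$ maps to \eqref{ses2}. This map induces $E\theta$ on the subsheaves and the identity on the quotients. Hence $E\theta$ is the identity under our identifications. All these kernels are canonical and commute with the stated restrictions.
\end{proof}

Apply this to a factor $(\A^2,UV)$ with $\Delta=\{V=0\}$. The category $\MF(\A^2,UV)$ is $D(\C)$, and its generator restricts to $\Cone(U)$ on $\Delta$. Using the K\"unneth formula, we obtain
\begin{equation}\label{B-annulus}
\CC(Z\times\A^2)\simeq\CC(Z)\boxtimes\bigl(D(\C)\to D(\C[U])\bigr),
\end{equation}
where the second factor is the complex \eqref{annulus}.

\subsection{Adding a Tate curve}

We give $\TT$ the potential $\eps t$. Let $\TT_l\simeq\A^2$ be the chart at the node $\Delta_l\cap\Delta_{l+1}$. On it $t=v_1v_2$, where $v_1$ and $v_2$ are equations of $\Delta_l$ and $\Delta_{l+1}$. Restriction to these two lines and to the node gives a square of categories $\mathcal Q_l$, with initial vertex $\MF(\TT_l,\eps t)$.

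\begin{prop}\label{tate-prop}
There is a graded equivalence $\CC(Z\times\TT)\simeq\CC(Z)\boxtimes\CC(\TT)$.
\end{prop}

\begin{proof}
Both sides are sheaves of complexes for the toric open sets of $\TT$. They vanish on the open orbit, where $t$ has no critical points. Non-adjacent charts meet only in this orbit. So it suffices to give equivalences over the $\TT_l$ which are isomorphic over each $\TT_l\cap\TT_{l+1}$. There is no cocycle condition.

Apply Proposition~\ref{blowup-prop} twice. Over $\TT_l$ the left side becomes the totalization of the triple complex $\CC(Z)\otimes\mathcal Q_l$, taken first in the first two indices. In the same way $\CC(\TT_l)\simeq\Tot(\mathcal Q_l)$, so the right side is the other totalization. Lemma~\ref{assoc-lem}(i) identifies the two.

Over an overlap only one divisor is present, and Proposition~\ref{blowup-prop} identifies the two sides directly. The restrictions of the equivalences from $\TT_l$ and $\TT_{l+1}$ differ from this identification by autoequivalences as in Lemma~\ref{assoc-lem}(ii). So both are isomorphic to it.

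The group $\Z$ acts freely on the set of charts and on the set of overlaps. We make the construction for $\TT_0$ and its two overlaps, and transport it by $\Z$. The resulting equivalence is $\Z$-equivariant, hence graded.
\end{proof}

\begin{lem}\label{B-torus}
There is a graded equivalence $\CC(\TT)\simeq\KK(\pm\eps)$, with a sign that does not depend on $\eps$.
\end{lem}

\begin{proof}
We use $\CC(\TT_l)\simeq\Tot(\mathcal Q_l)$. The terms of degree greater than $2$ vanish. In degrees $0$ and $2$ there is one exceptional object at each node, and these form a single orbit. In degree $0$ it is
\[
e=(\OO\xrightarrow{v_1}\OO\xrightarrow{\eps v_2}\OO).
\]
By Orlov's decomposition, $\CC_1(\TT)$ is generated by one copy of $D(\P^1)$ for each $\Delta_l$. By \eqref{tot-hom}, the only morphisms between different copies go from $y$ on $\Delta_l$ to $y'$ on $\Delta_{l+1}$. They are given by $\Hom(y|_o,y'|_o)$, where $o$ is the node.

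The restrictions of $e$ to $\Delta_l$ and $\Delta_{l+1}$ are the skyscrapers $\OO_\infty$ and $\OO_0$, up to shifts of opposite parity. The object $Ee$ is the fibre of the morphism $\theta$ between them that corresponds to the identity of $e|_o$. The odd endomorphisms of the two skyscrapers act on the two-dimensional space $e|_o$ as the two off-diagonal matrix units. So the identity generates $\End(e|_o)$ freely as a bimodule. Therefore composition with $\theta$,
\[
\Hom(y,\OO_\infty)\otimes\Hom(\OO_0,y')\to\Hom(y|_o,y'|_o),
\]
is an isomorphism for the two skyscrapers. Both sides are shifts of the bimodule $(y|_o)^\vee\otimes y'|_o$, whose endomorphism ring is local. So it is an isomorphism for all $y,y'$. Thus $\CC_1(\TT)$ is obtained from $D(\P^1)$ by freely adjoining $\theta$.

To find the parity of $\theta$, note that the pull-back of $e$ to $\{X_0=0\}\subset\ov Y_1(\TT)$ is zero in $\CC_1(\TT)$, since $\MF(\TT\times\A^1)=0$. So $Ee$ is a shift of the pull-back of $e$ to the union of the exceptional divisors. This is an extension of the pull-backs of $e|_{\Delta_l}$ and $e|_{\Delta_{l+1}}$, up to line bundles on the $\Delta_l$. These are skyscrapers of opposite parity, so $\theta:\OO_\infty\to\OO_0$ is even.

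By \eqref{tot-d}, the next differential restricts on $D(\Delta_l)$ to the sum of the fibres at the two nodes, and $E\theta$ is the identity of $e|_o$. The restrictions of $e$ to the two lines are the Koszul complexes of $\eps v_2$ and of $v_1$, running in opposite directions. In the standard bases this is \eqref{antidiag} with $s=\pm\eps$.
\end{proof}

\section{Matching the two sides: punctured surfaces}

\subsection{The categories with one stop}

We prove Theorem~\ref{stop-thm}. Choose $\eps$ so that the complexes in Lemmas~\ref{A-torus} and~\ref{B-torus} agree. The surface $\Sigma$ with its stop is the boundary connected sum of a disc, $g$ one-holed tori and $m-1$ annuli. The complex of the disc and the complex $\CC(\mathrm{point})$ are both $D(\C)$ in degree $0$.

Add the summands one at a time. Use Proposition~\ref{merge-prop} on the A-side, and Proposition~\ref{tate-prop} or \eqref{B-annulus} on the B-side. We obtain an isomorphism $\Gamma\simeq\Gamma_B$ preserving parity, and a graded equivalence of complexes
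\begin{equation}\label{cx-equiv}
\WW_\bullet(\Sigma)\simeq\CC\bigl(\TT^g\times(\A^2)^{m-1}\bigr).
\end{equation}
Collapsing the grading gives the theorem. \qed

\subsection{Localization}

The category $\WW(M)$ is the quotient of $\WW_n(\Sigma)$ by the image of $E$. By \eqref{no-crit}, the only component of $\ov Y\setminus Y$ which meets the critical locus is $H_{n-1}$. So $\MF(Y,w)$ is also the quotient by the image of $E$. Now \eqref{cx-equiv} gives a $\Gamma$-graded equivalence
\begin{equation}\label{graded-equiv}
\WW(M)\simeq\MF(Y,w),
\end{equation}
and Theorem~\ref{open-thm} follows. \qed

\section{Matching the two sides: closed surfaces}

We now assume the hypotheses of Theorem~\ref{main-thm}. Put $x_p=U_p$ for $p<m$, and $x_m=X_n$. Through \eqref{graded-equiv}, the category $\WW=\WW(M)$ is linear over $\C[x]=\C[x_1,\dots,x_m]$. The weight of $x_p$ in $H_1(M)$ is $e_p$. For $p<m$ this follows from \eqref{annulus}, and for $p=m$ from \eqref{relation}.

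The functions $X_0,\dots,X_{n-1}$, $t_j$ and $V_l$ vanish on the critical locus of $w$. So the quotient of this locus by $\Z^g$ is proper over $\Spec\C[x]$. Hence the morphism spaces of $\WW$ are finitely generated over $\C[x]$. Let $\WW^0\subset\WW$ be the subcategory of objects on which all $x_p$ act nilpotently. The Koszul complexes $\Kos(x;G)$ split-generate $\WW^0$ when $G$ runs through split-generators of $\WW$.

\subsection{Hochschild cohomology}

\begin{lem}\label{HH-lem}
The class of $x_p$ spans $H^0(S_{\{p\}})\subset SH_{e_p}$, and $HH^*(\WW^0)=\prod_JSH_J$.
\end{lem}

\begin{proof}
The category $\WW$ is homologically smooth \cite{Ga,GPS}. So its Hochschild complex is a summand of a finite complex built from morphism spaces, and $HH^*(\WW)$ is finitely generated over $\C[x]$. By weight, $x_r\in SH_{e_r}$ for all $r$. Since $SH_{je_p}\ne0$ for all $j$, the class $x_p$ is not nilpotent. It is homogeneous, so it spans $H^0(S_{\{p\}})$.

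The projection from modules over $\WW$ to modules over $\WW^0$ is local cohomology at the ideal $(x)$. So the Hochschild complex of $\WW^0$ is the derived $(x)$-adic completion of that of $\WW$. By finite generation, its cohomology is the ordinary completion.
\end{proof}

\begin{lem}\label{E2-lem}
Let $a=\sum c_px_p$ with all $c_p\ne0$. The cohomology of the differential $[a,-]$ on $HH^*(\WW^0)$ is concentrated in the bidegrees $(|J|,d)$ with $|J|+d\le n$.
\end{lem}

\begin{proof}
The differential has bidegree $(1,-1)$ and does not decrease the support of $J$. Filter by the size of the support. By Lemmas~\ref{SH-lem} and~\ref{HH-lem}, the graded piece with support $I$ is
\[
x^I\,\C[x_p:p\in I]\otimes H^*(S_I),\qquad x^I=\prod_{p\in I}x_p .
\]
We have $[x_p,x_r]=0$, since the $x_p$ are functions on $Y$. So the differential on this piece is $\sum_{p\in I}c_px_p\iota_p$, where the $\iota_p=x_p^{-1}[x_p,-]$ are anticommuting operators on $H^*(S_I)$.

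For $r\in I$ choose $\xi_r\in H^1(M)$ such that $\xi_r(e_r)=1$ and $\xi_r(e_p)=0$ for the other $p\in I$. Regard it as a class in $HH^1$, namely the derivation which multiplies a morphism by the value of $\xi_r$ on its weight. Then $[x_p,\xi_r]=\pm\xi_r(e_p)x_p$. By the Leibniz rule, the $\iota_p$ and the multiplications by the $\xi_r$ generate a Clifford algebra. Hence
\[
H^*(S_I)=\Lambda(\xi_r:r\in I)\otimes P_I,\qquad P_I=\bigcap_{p\in I}\ker\iota_p .
\]
Since $H^d(S_I)=0$ for $d>n$, the space $P_I$ lies in degrees at most $n-|I|$. Our graded piece is a Koszul complex, with cohomology $x^IP_I$.
\end{proof}

\subsection{Generation by tori}

Call a torus $\gamma_1\times\dots\times\gamma_n\subset M$ {\it small} if the $\gamma_i$ are exact circles bounding disjoint discs in $C$, each containing two marked points. Its first homology is spanned by $n$ classes $e_p+e_{p'}$, so it satisfies the condition of Sec.~\ref{rel-sec}.

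\begin{prop}\label{gen-prop}
Every brane lies in $\WW^0$, and the small tori split-generate $\WW^0$.
\end{prop}

\begin{proof}
A brane $L$ has finite-dimensional endomorphisms, so $x_p$ has finitely many eigenvalues on it. Twisting by a character $\chi$ of $H_1(M)/H_1(L)$ fixes $L$ and multiplies $x_p$ by $\chi(e_p)$. This takes infinitely many values, so all the eigenvalues are zero.

{\it Step 1: $\WW$ is split-generated by products of arcs with $2n$ distinct endpoints.} By Auroux's theorem, $\WW$ is generated by products $G$ of $n$ disjoint arcs with connected complement. Define the {\it defect} of $G$ as $2n$ minus the number of punctures at which its arcs end. Call the other punctures {\it free}. Suppose that $G$ has positive defect. We show that it vanishes in the quotient of $\WW$ by all such products of smaller defect.

Let $A$ be one of the arcs and let $r$ be free. Since the complement is connected, $A$ is a side of an ideal triangle with third vertex $r$ that misses the other arcs. This gives an exact triangle between $G$ and the two products in which $A$ is replaced by another side. Both have connected complement, and neither has larger defect. If one end of $A$ shares its puncture with another end, then the product in which that end has moved to $r$ has smaller defect. So in the quotient we may move the other end of $A$ to $r$. If the defect drops during one of these moves, we are done.

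Choose two consecutive ends at a puncture $p$. If they belong to the same arc, one move lowers the defect. Otherwise they belong to arcs $A$ and $B$, and we move the far ends of these to free punctures $r$ and $s$. Slide $A$ over $B$, which does not change the object, so that $A$ joins $r$ to $s$. Then move the end of $B$ from $p$ to a free puncture. Now $L_1=A$ and $L_2=B$ form a path which shares no puncture with the product $G'$ of the remaining arcs.

Extend this path through two more free punctures, by arcs $L_3$ and $L_4$. As in the proof of \cite[Prop.~3.3.1]{LP2}, slide $L_i$ over $L_{i+1}$ and then concatenate with $L_{i+2}$. This gives morphisms
\[
L_1\times L_2\times G'\to L_2\times L_3\times G'\to L_3\times L_4\times G'.
\]
The cone of the $i$-th morphism is $A_i\times L_{i+1}\times G'$, where $A_i$ joins the outer ends of $L_i$ and $L_{i+2}$. These cones have smaller defect, so both morphisms are invertible in the quotient. But their composite is zero, because there is no chord from $L_1$ to any arc of the last product. So $G$ vanishes in the quotient.

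{\it Step 2.} Let $G=A_1\times\dots\times A_n$ have defect zero. Since $m>3n$, we can choose disjoint sectors $N_i\subset\Sigma$ as follows. The sector $N_i$ is a disc containing $A_i$, its endpoints $p_i,p_i'$ and one free puncture $p_i''$. It is cut out by an arc with both ends at a further free puncture. Form an ideal triangle on $A_i$ with third vertex $p_i''$, and let $\gamma_i,\gamma_i'$ be circles around its other two sides.

These circles meet in two points. Surgery at one of the points gives the figure eight along $A_i$, with its lobes around $p_i$ and $p_i'$. Surgery is a mapping cone \cite[Sec.~5]{Ab}. The figure eight is the object $\Cone(y_i+b_iy_i':A_i\to A_i)$, where $y_i,y_i'$ are the chords around $p_i,p_i'$ and $b_i\in\C^*$ (see \cite{HKK}). Apply the functor $\bigotimes_i\WW(N_i)\to\WW$. It follows that the Koszul complex $G^\flat$ of the $n$ commuting endomorphisms $y_i+b_iy_i'$ of $G$ is generated by small tori.

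The object $\Kos(x;G)$ is $\Gamma$-graded and has finite-dimensional endomorphisms. The chords $y_i,y_i'$ have linearly independent weights, so $y_i+b_iy_i'$ acts nilpotently on it. Hence $\Kos(x;G)$ is split-generated by $\Kos(x;G^\flat)$, and therefore by $G^\flat$. By Step 1, the objects $\Kos(x;G)$ split-generate $\WW^0$.
\end{proof}

By Sec.~\ref{def-sec}, we may now regard $\FF(\ov M,D)$ as a deformation of $\WW^0$.

\subsection{The first order deformation}

Let $a_p\in HH^*(\WW^0)$ be the class of the coefficient of $q_p$ in this deformation.

\begin{lem}\label{first-lem}
We have $a_p=-c_px_p$ with $c_p\ne0$.
\end{lem}

\begin{proof}
For any finite quotient $\Gamma'$ of $\Gamma$ over $\Z/2$, the small tori with suitable local systems are $\Gamma'$-graded and split-generate $\WW^0$. So $a_p$ has degree $2-\delta_p$ in $\Gamma'$. The group $\Gamma$ is finitely generated and nilpotent, hence residually finite. Different pairs $(J,d)$ have different degrees in $\Gamma$. By Lemma~\ref{HH-lem}, $a_p$ is a multiple of $x_p$.

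Take $L=\prod\gamma_i$ and $L'=\prod\gamma_i'$ as in Step 2 above, with $p_1''=p$. Every complementary region of these circles contains a marked point. So we can choose an area form on $C$ for which they are exact, and a K\"ahler form on $\ov M$ that agrees with the product form away from the diagonal \cite{Pe}. The deformation does not depend on this choice \cite[Prop.~1.2]{PS}.

The $2^n$ points of $L\cap L'$ lie in different components of the space of paths from $L$ to $L'$ in $M$, because the classes $e_{p_i''}$ are independent modulo $H_1(L)+H_1(L')$. So in the exact category $\mu^1$ vanishes on $CF(L,L')$, and the endomorphisms of $L$ and $L'$ act diagonally on it. If $a_p$ were zero, the coefficient of $q_p$ in $\mu^1$ would be a difference of two such actions, and would be diagonal.

The only domain which covers $p$ once and no other marked point is the bigon between $\gamma_1$ and $\gamma_1'$. It has a unique holomorphic representative, constant in the other factors, and this representative is regular. The count is unchanged by perturbation. Indeed, there are no strips in $M$ to break off, and a nonconstant disc on $L$ or $L'$, or a nonconstant sphere, meets $D$ at least twice. So the coefficient of $q_p$ has an off-diagonal entry $\pm1$, and $a_p\ne0$.
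\end{proof}

\subsection{Proof of Theorem~\ref{main-thm}}\label{end-sec}

Set all $q_p=q$. Let $\alpha$ be the Maurer--Cartan element of $\FF(\ov M,D)$. On the B-side the $x_p$ are closed central elements, so the cochain of length zero
\[
\beta=-q\sum_pc_px_p
\]
is a Maurer--Cartan element. Transfer $\alpha$ and $\beta$ to a minimal model of the endomorphism algebra of $\Kos(x;G)$, where $G$ is a $\Gamma$-graded generator of $\WW$. This algebra is finite-dimensional.

{\it Step 1: $\alpha$ is gauge equivalent to $\beta-c'q^m$, with $c'=0$ unless $n=g$.} Let $\Gamma_N$ be the quotient of $\Gamma$ in which all $\delta_p$ are equal to a single element $\delta$, and $2N=0$. By \eqref{sum-delta}, the elements $1$ and $\delta$ generate a finite central subgroup, with defining relations $2N=0$ and $m\delta=2\kappa$. The fundamental group of a small torus maps into this subgroup. So we may choose $\alpha$ in its gauge class to be $\Gamma_N$-homogeneous, with $\deg q=\delta$. The element $\beta$ is homogeneous too. By Lemma~\ref{first-lem} we may assume that $\alpha\equiv\beta$ modulo $q^2$.

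We apply Lemma~\ref{gauge-lem}(i) to homogeneous cochains, by induction on $l\ge2$. The obstruction in order $l$ has degree $2-l\delta$. By Lemma~\ref{E2-lem}, its components have degrees $j(2-\delta)+d$ with $j,d\geq0$ and $j+d\le n$. These degrees agree exactly when
\[
l=j+rm,\qquad 2r\kappa\equiv2-2j-d\pmod{2N}
\]
for an integer $r$. Since $j\le n<m$, we have $r\ge0$. For $l$ below any given bound and $N$ large, the congruence is an equality. Its right side lies between $2-2n$ and $2$.

If $r=0$, then $l=j\le1$, which is excluded. Suppose that $r\ge1$. If $2n<g$, then $2r\kappa\le-2n$, and there is no solution. If $n>g$, then $2r\kappa\ge4$, and again there is none. If $n=g$, the only solution is $r=1$ and $j=d=0$. The obstruction is then a multiple of the unit in order $m$. We remove it by subtracting $c'q^m$ from $\beta$, which preserves the Maurer--Cartan equation.

Letting $N$ grow, we get the claim modulo every power of $q$. Lemma~\ref{gauge-lem}(ii) completes the step.

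We can rescale $U_l$ and $V_l$ inversely to each other. This preserves $w$ and rescales $X_n$ by \eqref{relation}. It changes the $c_p$ arbitrarily, subject to fixing their product. So we may assume that all $c_p$ equal one constant $c$. Then $\beta-c'q^m=w-W$.

{\it Step 2: the equivalence over $R$.} Let $\fY_0$ be the reduction of $\fY$ to $\C$. The objects of $\WW^0$ are supported on the locus along which we completed $Y$. Completion along the support does not change the split-closed category \cite{Or}. So $\WW^0\simeq\MF_0(\fY_0,w)$, linearly over $\C[x]$.

Use the \v Cech model given by the completed toric charts. An object is a $\Z^g$-equivariant collection of finite free $\Z/2$-graded modules on the charts, with an odd twisting cochain $\tau$ such that $\check d\tau+\tau^2=w$. Functions on a chart of $\fY$ are power series in $q^{1/e}$ with coefficients on the chart of $\fY_0$. The equation for a bounding cochain $b$ of the deformation $w-W$ at the value $\lambda$ is
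\[
\check d(\tau+b)+(\tau+b)^2=W-\lambda .
\]
Its solutions are precisely the objects of the \v Cech model of $\MF_0(\fY,W-\lambda)$, and the morphism complexes agree. With Step 1 this proves the first equivalence.

{\it Step 3: the generic fibre.} Put $\zeta=cqX_n$. Differentiating $W$ along the torus and in the variables $U_l$, we see that the functions
\[
X_i-\zeta\quad(i<n),\qquad \eps t_j+\zeta,\qquad U_lV_l+\zeta,\qquad V_l+cq
\]
lie in the Jacobian ideal on each chart. Invert $q$ and work modulo this ideal. Then all the $x_p$ are equal, and \eqref{relation} becomes
\[
f(x_p)=0,\qquad f(x)=x^{n+1}\pm(cq)^{m-\kappa}x^g .
\]
The Jacobian ideal acts locally by null-homotopic maps, and finitely many charts cover $\fY$. So for any object $\mathcal G$ of $\MF(\fY,W-\lambda)$ there is a $k$ such that all $f(x_p)^k$ act by zero on $\mathcal G$ over $\K$. Hence, over $\K$, the object $\mathcal G$ is a summand of its Koszul complex for $f(x_1)^k,\dots,f(x_m)^k$. Since $m>\kappa$, we have $f\equiv x^{n+1}$ modulo $q$, so this Koszul complex lies in $\MF_0$. Thus $\MF_0$ and $\MF$ have the same generic fibre, and the second equivalence follows from the first. \qed

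\end{document}
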